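\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\NP}{NP}
\DeclareMathOperator{\SP}{SP}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Stanley depth of high and low symbolic powers]{Stanley depth of high and low symbolic powers of squarefree monomial ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be a squarefree monomial ideal of $S=\K[x_1,\dots,x_n]$ with symbolic analytic spread $\ell_s(I)$. We prove that $\sdepth(S/I^{(k)})\geq n-\ell_s(I)$ and $\sdepth(I^{(k)})\geq n-\ell_s(I)+1$ for all $k\geq 1$, with equality for $k\gg 0$. Thus Stanley depth and depth coincide for all high symbolic powers, which answers a question of Seyed Fakhari. The same holds for integral closures of powers of any monomial ideal. Low powers behave differently: for every odd $k$, including $k=1$, there are graphs $G$ for which the depth of the $k$-th symbolic power of the cover ideal exceeds its Stanley depth by an arbitrarily large amount. The construction also disproves Katth\"an's conjecture $\sdepth(S/I)\geq\depth(S/I)-1$, and shows that all ordinary powers of a monomial ideal can violate Stanley's inequality.
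\end{abstract}

\subjclass[2020]{Primary: 13C15, 05E40; Secondary: 13F55, 52B20}

\keywords{Stanley depth, Symbolic power, Cover ideal, Analytic spread, Newton polyhedron}

\maketitle

\section{Introduction} \label{sec1}

Fix a field $\K$ and let $S=\K[x_1,\dots,x_n]$. A {\it Stanley decomposition} of a nonzero finitely generated $\mathbb{Z}^n$-graded $S$-module $M$ is a finite vector space decomposition $M=\bigoplus_i u_i\K[Z_i]$, where $u_i$ is homogeneous, $Z_i$ is a set of variables and $u_i\K[Z_i]$ is free over $\K[Z_i]$. The {\it Stanley depth} $\sdepth(M)$ is the largest value of $\min_i|Z_i|$ over all such decompositions. Stanley \cite{st} conjectured that every $M$ satisfies
$$\depth(M)\leq\sdepth(M),$$
which is now called {\it Stanley's inequality}.

Duval, Goeckner, Klivans and Martin \cite{dgkm} found a Stanley--Reisner ring for which the inequality fails by one. Katth\"an conjectured that a quotient $S/I$ by a monomial ideal never does worse (see \cite{ka} and \cite[Section 3.2]{dgkm}). For monomial ideals themselves, no counterexample seems to have been known. In \cite{sf17}, Seyed Fakhari asked whether the inequality is restored by passing to high powers.

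\begin{ques}[{\cite[Question 1.1]{sf17}}] \label{q1}
Does Stanley's inequality hold for $I^k$ and $S/I^k$ when $I$ is a monomial ideal and $k\gg0$?
\end{ques}

\begin{ques}[{\cite[Question 1.2]{sf17}}] \label{q2}
Does it hold for $I^{(k)}$ and $S/I^{(k)}$ when $I$ is a squarefree monomial ideal and $k\gg0$?
\end{ques}

The main result of \cite{sf17} settles Question \ref{q2} for the cover ideal $J(G)$ of a graph with ordered matching number $\nu_o(G)$. It gives
$$\sdepth(J(G)^{(k)})\geq n-\nu_o(G)\quad\text{and}\quad\sdepth(S/J(G)^{(k)})\geq n-\nu_o(G)-1,$$
and hence Stanley's inequality for $k\geq2\nu_o(G)-1$. The limits of the two sequences were left undetermined. The exponent from which the depth is constant was later bounded more sharply in \cite{bhht,sfy}. For an arbitrary squarefree monomial ideal, Seyed Fakhari \cite[Theorem 4.4]{sf20} proved that both sequences converge, and Lewis \cite{le} did the same for integral closures of powers. Question \ref{q2} was also answered for matroids, where the limit for the quotient is known \cite[Theorem 4.7]{sf20}. Other special cases are surveyed in \cite{sf19}.

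In this paper we answer both questions. Our main result, Corollary \ref{sym}, states that every squarefree monomial ideal satisfies
$$\sdepth(I^{(k)})\geq n-\ell_s(I)+1\quad\text{and}\quad\sdepth(S/I^{(k)})\geq n-\ell_s(I)$$
for all $k\geq1$, and that {\it both are equalities for $k\gg0$}. So Question \ref{q2} has a positive answer, and Stanley depth is eventually equal to depth. In particular, the bounds of \cite{sf17} are the exact limits (Corollary \ref{cover}). These statements come from two theorems on polyhedra, Theorems \ref{lower} and \ref{upper}. They also prove the conjecture of \cite{sf13} on integrally closed ideals (Corollary \ref{int}).

It is then natural to ask whether, for cover ideals, the restriction on $k$ can be dropped. It cannot. We show in Theorems \ref{gap} and \ref{odd} that for every odd $k\geq1$ the difference
$$\depth(J(G)^{(k)})-\sdepth(J(G)^{(k)})$$
is unbounded as $G$ varies. Hence Stanley's conjecture is false for ideals, and no threshold independent of $G$ exists. Theorem \ref{gap} also disproves Katth\"an's conjecture. Finally, Corollary \ref{ord} answers both parts of Question \ref{q1} negatively. We do not know whether $J(G)^{(k)}$ can violate Stanley's inequality for an even $k$, or whether $S/J(G)^{(k)}$ ever violates it.

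\section{Preliminaries} \label{sec2}

Throughout, monomial ideals are nonzero and proper unless stated otherwise, so that $\depth(I)=\depth(S/I)+1=n-\pd(I)$. Graphs are simple and have at least one edge. We write $[n]=\{1,\dots,n\}$, and $e_1,\dots,e_n$ is the standard basis of $\R^n$. A Stanley decomposition of $I$ (or $S/I$) is the same as a finite partition of the set of exponents of monomials in $I$ (or outside $I$) into {\it pieces} $u+\N^Z$ with $Z\subseteq[n]$. Translating the pieces and intersecting them with $\N^n$ gives the well-known inequality $\sdepth(I:w)\geq\sdepth(I)$ for every monomial $w$.

\begin{dfn}
An {\it upper polyhedron} is a set $P={\rm conv}(V)+\R^n_{\geq0}$, where $V$ is a nonempty finite subset of $\R^n_{\geq0}\setminus\{0\}$. We denote by $I_P$ the ideal spanned by the monomials $x^a$ with $a\in P\cap\N^n$, and by $c(P)$ the largest dimension of a compact face of $P$.
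\end{dfn}

The {\it Newton polyhedron} $\NP(I)$ is the convex hull of the exponents of the monomials in $I$. The integral closure of $I^k$ is $\overline{I^k}=I_{k\NP(I)}$. If $I$ is squarefree with minimal primes $\mathfrak p_1,\dots,\mathfrak p_r$, then its $k$-th {\it symbolic power} is $I^{(k)}=\bigcap_j\mathfrak p_j^k=I_{k\SP(I)}$, where
$$\SP(I)=\Big\{a\in\R^n_{\geq0}\ \Big|\ \sum_{x_i\in\mathfrak p_j}a_i\geq1\text{ for all }j\Big\}.$$
We put $I^{(k)}=S$ for $k\leq0$. With $\mathfrak m=(x_1,\dots,x_n)$, the {\it analytic spread} $\ell(I)$ and the {\it symbolic analytic spread} $\ell_s(I)$ are the Krull dimensions of $\bigoplus_kI^k/\mathfrak mI^k$ and $\bigoplus_kI^{(k)}/\mathfrak mI^{(k)}$. One has
\begin{equation}\label{spread}
\ell(I)=c(\NP(I))+1\quad\text{and}\quad\ell_s(I)=c(\SP(I))+1.
\end{equation}
The first formula is due to Bivi\`a-Ausina \cite{ba}. The second follows from it, because $\NP(I^{(d)})=d\SP(I)$ and $\ell(I^{(d)})=\ell_s(I)$ for a suitable $d$; see \cite{le} and the proof of \cite[Theorem 3.6]{sf20}. By \cite{ht} and \cite[Theorem 2.4]{hktt}, for $k\gg0$ we have
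\begin{equation}\label{limdepth}
\depth(S/\overline{I^k})=n-\ell(I)\quad\text{and}\quad\depth(S/I^{(k)})=n-\ell_s(I).
\end{equation}
The second equality holds for $k\geq n(n+1){\rm bight}(I)^{n/2}$, where ${\rm bight}(I)$ is the largest height of a minimal prime of $I$.

The {\it cover ideal} of a graph $G$ on the vertices $x_1,\dots,x_n$ is the intersection $J(G)$ of the ideals $(x_i,x_j)$ over the edges $x_ix_j$. The {\it ordered matching number} $\nu_o(G)$ is the largest size of a matching $a_1b_1,\dots,a_rb_r$ such that the $a_i$ are independent and $a_ib_j$ is an edge only if $i\leq j$. By \cite{cv,hktt} (see also \cite[Theorem 3.1]{sf17} and its proof),
\begin{equation}\label{nu}
\ell_s(J(G))=\nu_o(G)+1\quad\text{and}\quad\pd(J(G)^{(k)})\leq\nu_o(G)\text{ for all }k.
\end{equation}
Projective dimension is additive on products of ideals in disjoint sets of variables. Moreover, by \cite{he}, which extends \cite{km}, any two monomial ideals satisfy
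\begin{equation}\label{cap}
\pd(I\cap I')\leq\pd(I)+\pd(I').
\end{equation}

A simplicial complex is {\it $d$-Leray} if the reduced homology over $\K$ of all its induced subcomplexes vanishes in degrees $\geq d$. Equivalently, its Stanley--Reisner ring has regularity at most $d$. The flag complexes are the independence complexes $\Ind(G)$. By Terai's theorem, $\pd(J(G))\leq d$ if and only if $\Ind(G)$ is $d$-Leray (see \cite[Chapter 8]{hh}).

An {\it interval} with {\it bottom} $R$ and {\it top} $F$ is a set $\{\sigma\mid R\subseteq\sigma\subseteq F\}$. Let $\rho(\Delta)$ be the least $r$ such that the complex $\Delta$ has a partition into intervals whose bottoms have size at most $r$. As in \cite{hvz}, we may restrict a Stanley decomposition to the squarefree monomials. This shows that if $\sdepth(\K[\Delta])\geq d$, then $\Delta$ has an interval partition whose tops have size at least $d$. The squarefree monomials of $J(G)$ correspond to the complements of independent sets, so it also shows that
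\begin{equation}\label{rho}
\sdepth(J(G))\leq n-\rho(\Ind(G)).
\end{equation}

\section{Main results} \label{sec3}

We begin with the lower bound. Its proof combines two standard tools of discrete geometry: lexicographic triangulations, and half-open decompositions defined by a generic direction (see, e.g., \cite{kv}).

\begin{thm} \label{lower}
Let $P\subseteq\R^n$ be an upper polyhedron. Then
$$\sdepth(I_P)\geq n-c(P)\quad\text{and}\quad\sdepth(S/I_P)\geq n-c(P)-1.$$
\end{thm}

\begin{proof}
Let $t=c(P)$, let $v_1,\dots,v_r$ be the vertices of $P$, and put $\mathbf 1=e_1+\dots+e_n$. For $z=(s,\mu_1,\dots,\mu_n,\lambda_1,\dots,\lambda_r)$ set
$$\pi(z)=-s\mathbf 1+\sum_i\mu_ie_i+\sum_j\lambda_jv_j.$$
We say that $z$ {\it represents} $\pi(z)$ if $z\geq0$ and $\sum_j\lambda_j=1$. Every $a\in\R^n$ has a representation. Let $z(a)$ be the one for which $(-s,\mu,\lambda)$ is lexicographically largest. It exists because the minimum of $s$ is attained, and the representations attaining it form a polytope. The $s$-coordinate of $z(a)$ is zero exactly when $a\in P$.

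Let $\Sigma$ be the finite set of supports of the vectors $z(a)$. For $\sigma\in\Sigma$, let $A_\sigma$ be the affine space of all $z$ supported in $\sigma$ with $\sum_j\lambda_j=1$. It has dimension $|\sigma|-1$.

\smallskip
{\bf Claim 1.} The map $\pi$ is injective on $A_\sigma$, and $z=z(\pi(z))$ for every nonnegative $z\in A_\sigma$.

{\it Proof of the claim.} Let $\sigma$ be the support of $z(a)$. If $d\neq0$ is the difference of two points of $A_\sigma$ with the same image, then both $z(a)\pm\varepsilon d$ represent $a$ for small $\varepsilon>0$. One of them is better than $z(a)$, which is impossible. Next, let $z\in A_\sigma$ be nonnegative and suppose that $d=z(\pi(z))-z\neq0$. Then $d$ is nonnegative outside $\sigma$, so $z(a)+\varepsilon d$ is again a better representation of $a$.

\smallskip
{\bf Claim 2.} Every $\sigma\in\Sigma$ contains at most $t+1$ of the coordinates $\lambda_j$.

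{\it Proof of the claim.} Let $b$ be the barycenter of the vertices $v_j$ with $\lambda_j\in\sigma$. By Claim 1, these vertices are affinely independent, and $z(b)$ has $s=0$ and $\mu=0$. Let $F$ be the face of $P$ having $b$ in its relative interior. It contains all these vertices. If $F$ were unbounded, then $b-d\in F$ for some nonzero $d\geq0$. This would give a representation of $b$ with $s=0$ and $\mu\neq0$, which is better than $z(b)$. So $F$ is compact and the claim follows.

\smallskip
By Claim 1, $|\sigma|\leq n+1$ for all $\sigma\in\Sigma$. Choose $w\in\R^n_{>0}$ which is not parallel to any of the proper affine subspaces $\pi(A_\sigma)$ with $|\sigma|\leq n$. The set of points $a$ for which $z(a)$ has a given support is convex, by Claim 1. Hence, for each $a$, the support of $z(a+\varepsilon w)$ is a fixed set $\sigma(a)$ for all small $\varepsilon>0$, and $|\sigma(a)|=n+1$. Thus the sets $H_\sigma=\{a\mid\sigma(a)=\sigma\}$ with $|\sigma|=n+1$ partition $\R^n$.

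Fix such a $\sigma$ and put $Z=\{i\mid\mu_i\in\sigma\}$. The map $\pi:A_\sigma\to\R^n$ is bijective, and the $n+1$ coordinates of its inverse are affine functions $f$ on $\R^n$. By Claim 1, $a\in H_\sigma$ if and only if $f(a+\varepsilon w)>0$ for each of these functions and all small $\varepsilon>0$. This condition reads $f(a)\geq0$ if $f$ is strictly increasing in the direction $w$, and $f(a)>0$ otherwise. Fixing the values of $s$ and $\lambda$, we see that $H_\sigma$ is a disjoint union of sets
\begin{equation}\label{cone}
-s\mathbf 1+\sum_j\lambda_jv_j+\sum_{i\in Z}L_ie_i,\qquad L_i=[0,\infty)\text{ or }L_i=(0,\infty).
\end{equation}
If $s\notin\sigma$, then $H_\sigma\subseteq P$, and $|Z|\geq n-t$ by Claim 2. If $s\in\sigma$, then $|Z|\geq n-t-1$. In this case every $a\in H_\sigma$ satisfies $a+\varepsilon w\notin P$ for small $\varepsilon>0$, and so $a\notin P$.

A set (\ref{cone}) meets $\N^n$ in the empty set or in a piece $u+\N^Z$. Only finitely many of these intersections are nonempty. Indeed, two sets with the same $\sigma$ and the same coordinates outside $Z$ intersect, hence coincide, and these coordinates are bounded above by the largest entry of the $v_j$. We have obtained the required Stanley decompositions of $I_P$ and $S/I_P$.
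\end{proof}

Next we show that these bounds are attained by large dilates of $P$. We state the result in a form that also covers ordinary powers.

\begin{thm} \label{upper}
Let $P\subseteq\R^n$ be an upper polyhedron and let $M_k\subseteq I_{kP}$, $k\geq1$, be monomial ideals. Assume that the distance from a point of $kP$ to the set of exponents of monomials of $M_k$ is bounded by a constant independent of the point and of $k$. Then for $k\gg0$,
$$\sdepth(M_k)\leq n-c(P)\quad\text{and}\quad\sdepth(S/M_k)\leq n-c(P)-1.$$
\end{thm}

\begin{proof}
Let $F$ be a compact face of dimension $t=c(P)$, and let $F'$ be a $t$-simplex in its relative interior. Below, {\it near} means within a distance bounded independently of $k$.

Choose a linear form $\omega$ whose minimum on $P$ is attained exactly on $F$. As $F$ is compact, all coefficients of $\omega$ are positive. Given $y\in kF'$, pick $x^a\in M_k$ with $a$ near $y$, and a minimal generator $x^b$ of $M_k$ dividing $x^a$. Since $\omega(b)\geq\omega(y)$, the number $\omega(a-b)$ is bounded, and so $b$ is near $y$. Let $\Gamma_k$ be the set of all $b$ obtained in this way. Balls of a fixed radius around the points of $\Gamma_k$ cover $kF'$. Therefore
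\begin{equation}\label{many}
|\Gamma_k|\geq\gamma k^t\quad\text{for some constant }\gamma>0.
\end{equation}

For a piece $u+\N^Z$ of a Stanley decomposition, put $B=[n]\setminus Z$ and write $u_B$ for the projection of $u$ to $\R^B$. Two pieces with the same $B$ and the same $u_B$ intersect. So the pair $(B,u_B)$ determines the piece.

Suppose that $M_k$ has a decomposition with $|B|\leq t-1$ for all pieces. Every $b\in\Gamma_k$ is the initial point $u$ of a piece, and its coordinates are $O(k)$. Hence $|\Gamma_k|=O(k^{t-1})$, which contradicts (\ref{many}) for large $k$.

Suppose now that $S/M_k$ has a decomposition with $|B|\leq t$ for all pieces. Then
$$\prod_{i=1}^n(1-x_i)\sum_{x^a\notin M_k}x^a=\sum_{\text{pieces}}x^u\prod_{i\in B}(1-x_i).$$
A minimal generator of $M_k$ has coefficient $-1$ on the left. So every $b\in\Gamma_k$ equals $u+\sum_{i\in T}e_i$ for some piece and some $T\subseteq B$. Such a piece has $u$ near a point $y\in kF'$, and it accounts for at most $2^n$ elements of $\Gamma_k$.

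We show that, for large $k$, the projection of $F$ to $\R^B$ has dimension less than $t$ for every such piece. Otherwise $|B|=t$ and the affine hull of $F$ projects onto $\R^B$. Then there is a vector $d$, depending only on $B$, such that $F'+d\subseteq F$ and $d_i<0$ for all $i\in B$. Pick $x^a\in M_k$ with $a$ near $y+kd\in kF$. For large $k$ we have $a_B\leq u_B$. Then the exponent of ${\rm lcm}(x^a,x^u)\in M_k$ lies in $u+\N^Z$, which is absurd.

Thus $u_B$ is a lattice point near the $k$-th dilate of a fixed polytope of dimension less than $t$. There are $O(k^{t-1})$ such points, and this again contradicts (\ref{many}).
\end{proof}

Rounding coordinates up shows that $M_k=I_{kP}$ satisfies the hypothesis of Theorem \ref{upper}. Since $c(kP)=c(P)$, Theorems \ref{lower} and \ref{upper} with (\ref{spread}) and (\ref{limdepth}) give our answer to Question \ref{q2}.

\begin{cor} \label{sym}
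Let $I\subset S$ be a squarefree monomial ideal.
\begin{itemize}
\item[(i)] For all $k\geq1$, $\sdepth(I^{(k)})\geq n-\ell_s(I)+1$ and $\sdepth(S/I^{(k)})\geq n-\ell_s(I)$.
\item[(ii)] Both modules satisfy Stanley's inequality for $k\geq n(n+1){\rm bight}(I)^{n/2}$.
\item[(iii)] For all $k\gg0$,
\begin{align*}
\sdepth(I^{(k)})&=\depth(I^{(k)})=n-\ell_s(I)+1,\\
\sdepth(S/I^{(k)})&=\depth(S/I^{(k)})=n-\ell_s(I).
\end{align*}
\end{itemize}
\end{cor}

By (\ref{nu}), this determines the limits left open in \cite{sf17}.

\begin{cor} \label{cover}
Let $G$ be a graph with $n$ vertices. For all $k\gg0$,
$$\sdepth(J(G)^{(k)})=n-\nu_o(G)\quad\text{and}\quad\sdepth(S/J(G)^{(k)})=n-\nu_o(G)-1.$$
\end{cor}

Part (i) of the next corollary, for $k=1$, is \cite[Conjecture 2.6]{sf13}. Part (ii) is an analogue of the Burch--Brodmann inequality for Stanley depth.

\begin{cor} \label{int}
Let $I\subset S$ be a monomial ideal.
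\begin{itemize}
\item[(i)] For all $k\geq1$, $\sdepth(\overline{I^k})\geq n-\ell(I)+1$ and $\sdepth(S/\overline{I^k})\geq n-\ell(I)$. For $k\gg0$ these are equalities, and both modules have Stanley depth equal to their depth.
\item[(ii)] For $k\gg0$, $\sdepth(I^k)\leq n-\ell(I)+1$ and $\sdepth(S/I^k)\leq n-\ell(I)$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) follows like Corollary \ref{sym}, with $P=\NP(I)$. For (ii), write a point of $kP$ as $\sum_j\lambda_jv_j+\mu$, where the $x^{v_j}$ generate $I$, $\lambda,\mu\geq0$ and $\sum_j\lambda_j=k$. Round $\mu$ up, and round the $\lambda_j$ to integers with sum $k$. This shows that Theorem \ref{upper} applies to $M_k=I^k$.
\end{proof}

We now turn to low powers. The starting point is a flag variant of the five-facet relative complex in \cite[Remark 3.6]{dgkm}. Let $X$ be the independence complex of the graph on $[8]$ formed by the cycle $26,63,37,72$ and the pendant edges $25,68,31,74$. Its facets are
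$$1458,\ 1248,\ 3458,\ 2348,\ 1456,\ 1578,\ 1567.$$
Let $A$ be the subcomplex with facets
$$\tau_1=124,\quad\tau_2=234,\quad\tau_3=345,\quad\tau_4=456,\quad\tau_5=567,\quad\tau_6=578.$$
Both lists are shellings, and the restriction faces for $X$ are $\emptyset,2,3,23,6,7,67$. So $\K[X]$ is Cohen--Macaulay of dimension $4$ and regularity $2$, and $\K[A]$ is Cohen--Macaulay of dimension $3$. Consequently $X$ is $2$-Leray, and the kernel $\K[Q]$ of $\K[X]\to\K[A]$ has depth $4$. Here $Q=X\setminus A$ consists of the seven facets of $X$, the seven edges $15,16,17,18,28,38,48$, and the fourteen triangles
$$128,\ 145,\ 146,\ 148,\ 156,\ 157,\ 158,\ 167,\ 178,\ 238,\ 248,\ 348,\ 358,\ 458.$$

The idea of enlarging the defect by tensor powers is raised in \cite[Section 2]{ka}. We carry it out with the fooling set argument from communication complexity. An element of $Q^m$ is regarded as the disjoint union of its $m$ components.

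\begin{lem} \label{fool}
Let $g\geq0$ and $m\geq1$ be integers with
\begin{equation}\label{m}
\sum_{i=0}^g\binom{2m}{i}<\Big(\frac87\Big)^m.
\end{equation}
Then every interval partition of $Q^m$ has a bottom of size greater than $2m+g$ and a top of size less than $4m-g$.
\end{lem}

\begin{proof}
Consider the eight faces
$$358,\ 458,\ 145,\ 146,\qquad1248,\ 2348,\ 1567,\ 1578.$$
Any two of the four triangles intersect in a face of $A$, and none of them lies in one of the four listed facets. So no interval contained in $Q$ contains two of these eight faces. An interval in $Q^m$ is a product of intervals in $Q$, and therefore a partition of $Q^m$ has at least $8^m$ intervals. Their bottoms are distinct, and so are their tops.

The elements of $Q^m$ are counted by size by the polynomial $(7z^2(1+z)^2)^m$. Hence exactly $7^m\sum_{i\leq g}\binom{2m}{i}<8^m$ of them have size at most $2m+g$, and equally many have size at least $4m-g$.
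\end{proof}

In \cite[Theorem 3.1]{dgkm}, many copies of a complex are glued along an induced subcomplex and the pigeonhole principle is applied. Our $A$ is not induced, so we glue in six steps, one for each facet of $A$. The labelling is that of the secret sharing scheme of Ito, Saito and Nishizeki \cite{isn}. Fix $N\geq2$. For $0\leq j\leq6$, $s\in[N]^j$, $v\in[8]$ and $\sigma\in X$, put
$$v_s=\big(v,\ (s_i)_{i\leq j,\ v\notin\tau_i}\big),\qquad\sigma_s=\{v_s\mid v\in\sigma\}.$$
We call the two entries of $v_s$ its {\it type} and its {\it label}. Let $C_j$ be the complex formed by all the sets $\sigma_s$, and put $C=C_6$.

\begin{lem} \label{leray}
The complex $C$ is flag and $2$-Leray.
\end{lem}

\begin{proof}
Take pairwise adjacent vertices of $C_j$. Their types form a face $\sigma$, since $X$ is flag. Their labels agree wherever two of them are defined, so they extend to a common $s$. Hence $C_j$ is flag.

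We show by induction that $C_j$ is $2$-Leray, starting from $C_0=X$. The complex $C_j$ is the union of $N$ copies of $C_{j-1}$, one for each value of $s_j$. Any two copies intersect in the subcomplex $Y$ of $C_{j-1}$ induced on the vertices with type in $\tau_j$. By the Mayer--Vietoris sequence, applied to induced subcomplexes and adding one copy at a time, it suffices to show that $Y$ is $1$-Leray.

For each $v$, the indices $i$ with $v\in\tau_i$ are consecutive. So the label of a vertex of $Y$ is a word $(s_1,\dots,s_l)$ whose length depends only on the type. Two distinct vertices of $Y$ are adjacent exactly when one label is a prefix of the other. In a connected induced subcomplex of $Y$, a shortest label is therefore a prefix of all the labels, as one sees by moving along paths. Such a subcomplex is a cone, and so $Y$ is $1$-Leray.
\end{proof}

We are now in a position to construct the counterexamples.

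\begin{thm} \label{gap}
Let $g\geq0$ be an integer.
\begin{itemize}
\item[(i)] There is a graph $H$ with $\rho(\Ind(H))>\pd(J(H))+g$. In particular,
$$\sdepth(J(H))<\depth(J(H))-g.$$
For $g=0$ one can take $\pd(J(H))\leq2$.
\item[(ii)] There is a simplicial complex $\Gamma$ with $\sdepth(\K[\Gamma])<\depth(\K[\Gamma])-g$.
\end{itemize}
\end{thm}

\begin{proof}
Choose $m$ satisfying (\ref{m}); for $g=0$ take $m=1$. Let $|X|$ be the number of faces of $X$, take $N>|X|^m$, and let $\Delta$ be the join of $m$ copies of $C$. The faces of $\Delta$ are the sets $\sigma_s$ with $\sigma\in X^m$ and $s\in[N]^{6m}$. Those with $\sigma\notin Q^m$ form a subcomplex $D$. Such a face is independent of at least one coordinate of $s$, so
$$|D|\leq|X|^mN^{6m-1}<N^{6m}.$$
If $\sigma\in Q^m$, then no component of $\sigma$ lies in any $\tau_i$, so $\sigma_s$ determines $s$. Hence $\Delta\setminus D$ is the disjoint union of the $N^{6m}$ copies $Q_s=\{\sigma_s\mid\sigma\in Q^m\}$ of $Q^m$.

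Let $\Lambda$ be a simplex on $4m$ new vertices and put $\Gamma=\Delta\cup(D*\Lambda)$. Every face of $\Gamma$ containing an element of $Q_s$ belongs to $Q_s$.

\smallskip
{\bf Claim.} Every interval partition of $\Delta$ or of $\Gamma$ contains a partition of some $Q_s$.

{\it Proof of the claim.} At most $|D|$ intervals have their bottom in $D$. So there is an $s$ such that no interval has its top in $Q_s$ and its bottom in $D$. An interval meeting $Q_s$ has its top in $Q_s$. Its bottom is then in $Q_s$ too, so the whole interval lies in $Q_s$.

\smallskip
(i) By Lemma \ref{leray}, $C=\Ind(H_0)$ for a graph $H_0$ with $\pd(J(H_0))\leq2$. Let $H$ be the disjoint union of $m$ copies of $H_0$. Then $\Ind(H)=\Delta$ and $\pd(J(H))\leq2m$. The claim and Lemma \ref{fool} give $\rho(\Delta)>2m+g$. Now use (\ref{rho}).

(ii) There is an exact sequence
$$0\longrightarrow\bigoplus_sM_s\longrightarrow\K[\Gamma]\longrightarrow\K[D*\Lambda]\longrightarrow0,$$
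where $M_s$ is spanned by the monomials with support in $Q_s$. The module $M_s$ is isomorphic to $\K[Q]^{\otimes m}$, with the variables outside the $s$-th copy acting as zero. So it has depth $4m$. The last term is a polynomial ring in $4m$ variables over $\K[D]$. Hence $\depth(\K[\Gamma])\geq4m$. The claim and Lemma \ref{fool} give $\sdepth(\K[\Gamma])<4m-g$.
\end{proof}

To pass from $k=1$ to higher symbolic powers we need one more counting lemma.

\begin{lem} \label{join}
If a complex $\Theta$ has more facets than $\Delta$ has faces, then $\rho(\Delta*\Theta)\geq\rho(\Delta)+1$.
\end{lem}

\begin{proof}
In an interval partition of $\Delta*\Theta$, at most $|\Delta|$ bottoms contain no vertex of $\Theta$. The top of an interval contains at most one facet of $\Theta$. So there is a facet $F$ of $\Theta$ such that every interval meeting $\{\sigma\cup F\mid\sigma\in\Delta\}$ has a vertex of $\Theta$ in its bottom. Intersecting the intervals with this set and removing $F$ gives a partition of $\Delta$ in which every bottom has lost a vertex.
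\end{proof}

\begin{thm} \label{odd}
For every odd $k\geq1$ and every $g\geq0$, there is a graph $G$ with
$$\sdepth(J(G)^{(k)})<\depth(J(G)^{(k)})-g.$$
\end{thm}

\begin{proof}
Write $k=2j+1$. By Theorem \ref{gap} we may assume $j\geq1$, and we may choose a graph $H$ with $\rho(\Ind(H))>p+g+1$, where $p=\pd(J(H))$. Let $h=|V(H)|$.

The {\it half graph} of length $l$ has vertices $y_1,\dots,y_l,y'_1,\dots,y'_l$ and edges $y_iy'_{i'}$ for $i\leq i'$. Let $G_0$ be the disjoint union of $H$ and $hk$ complete graphs. Let $E$ be a disjoint union of $h$ half graphs, and divide the index set of each into $j$ consecutive blocks, numbered $1,\dots,j$. The sizes of the complete graphs and of the blocks will be chosen later. Let $G$ be obtained from $G_0\sqcup E$ by joining every vertex of $G_0$ to every primed vertex of $E$. Put $n=|V(G)|$ and $q=p+hk+hj$.

\smallskip
{\bf Claim.} For any choice of sizes, $\pd(J(G)^{(k)})\leq q+1$.

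{\it Proof of the claim.} The cover ideal of a half graph $W$ is generated by the monomials $y_1\cdots y_cy'_{c+1}\cdots y'_l$ with $0\leq c\leq l$. In this order the successive colon ideals are $(y'_c)$, so $\pd(J(W))=1$. We have $(y,y')^\theta=\bigcap_{a=1}^\theta(y^a,y'^{\,\theta+1-a})$. Thus $J(W)^{(\theta)}$ is an intersection of $\theta$ ideals, each obtained from $J(W)$ by replacing the variables with powers. Such a substitution is flat, so (\ref{cap}) gives $\pd(J(E)^{(\theta)})\leq h\theta$.

A complete graph has $\nu_o=1$. By (\ref{nu}) and Hilbert's syzygy theorem, $\pd(J(G_0)^{(i)})$ is $0$ for $i\leq0$, at most $p+hk$ for $i=1$, and at most $h+hk$ for $i\geq2$. It follows that
\begin{equation}\label{q}
\pd\big(J(G_0)^{(i)}J(E)^{(\theta)}\big)\leq q\quad\text{if }0\leq\theta\leq k\text{ and }i\leq k-2\theta.
\end{equation}
Indeed, $i=1$ forces $\theta\leq j$, and $i\geq2$ forces $\theta\leq j-1$ because $k$ is odd.

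Let $f$ be the product of the vertices of $G_0$, and $f'$ the product of the primed vertices. The edges between $G_0$ and $E$ impose on a monomial exactly the condition that it lie in $(f,f')^k$. Therefore $J(G)^{(k)}=L_0+\dots+L_k$, where
$$L_\theta=J(G)^{(k)}\cap(f^\theta f'^{\,k-\theta})=f^\theta f'^{\,k-\theta}J(G_0)^{(k-2\theta)}J(E)^{(\theta)}.$$
Similarly, for $1\leq\theta\leq k$,
$$(L_0+\dots+L_{\theta-1})\cap L_\theta=f^\theta f'^{\,k-\theta+1}J(G_0)^{(k-2\theta)}J(E)^{(\theta-1)}.$$
By (\ref{q}), all the $L_\theta$ and all these intersections have projective dimension at most $q$. The claim follows by induction from the exact sequences $0\to L\cap L'\to L\oplus L'\to L+L'\to0$.

\smallskip
Let $w$ be the monomial with exponent $j$ at each vertex of $G_0$, and with exponents $j-b$ at $y_i$ and $j+b$ at $y'_i$ when $i$ lies in block $b$. The exponents at the two ends of an edge add up to $k-1$ if the edge lies in $G_0$ or within one block. They add up to at least $k$ for all other edges. Hence $J(G)^{(k)}:w=J(G')$, where $G'$ is the disjoint union of $H$, the $hk$ complete graphs, and $hj$ half graphs, one for each block.

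The independence complex of a complete graph on $l$ vertices has $l$ facets, and that of a half graph of length $l$ has $l+1$. Choose the $hk+hj$ sizes one after another, each large enough for Lemma \ref{join} to apply. Then
$$\rho(\Ind(G'))\geq\rho(\Ind(H))+hk+hj>q+g+1.$$
By (\ref{rho}) and the claim,
$$\sdepth(J(G)^{(k)})\leq\sdepth(J(G'))<n-q-1-g\leq\depth(J(G)^{(k)})-g.\qedhere$$
\end{proof}

We close with Question \ref{q1}. The ideal used below is modelled on \cite[Example 2.5]{sf13}.

\begin{cor} \label{ord}
For every $g\geq0$ there is a monomial ideal $I$ such that $\sdepth(I^k)<\depth(I^k)-g$ for all $k\geq1$. There is also a monomial ideal $I$ in a polynomial ring $T$ such that $\sdepth(T/I^k)<\depth(T/I^k)-g$ for all $k\geq1$.
\end{cor}

\begin{proof}
Let $L\subset S$ be a monomial ideal, $T=S[y,z]$ and $I=(y^2,z^2)+yzLT$. Since $(yz)^2\in(y^2,z^2)^2$, we have
$$I^k=(y^2,z^2)^k+yzL(y^2,z^2)^{k-1}=\bigoplus_{a,b\geq0}L_{a,b}\,y^az^b.$$
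Here $L_{a,b}=0$ if $a+b<2k$, $L_{a,b}=L$ if $a+b=2k$ with $a$ odd, and $L_{a,b}=S$ otherwise. So, as an $S$-module, $T/I^k$ is the direct sum of a free module of finite rank and $k$ copies of $S/L$. Hence $\depth(T/I^k)=\depth(S/L)$ and $\depth(I^k)=\depth(L)$.

Restrict a Stanley decomposition of $I^k$ or $T/I^k$ to the monomials in $yz^{2k-1}S$. This gives a decomposition of $L$ or $S/L$, and each piece loses at most the two variables $y,z$. For $T/I^k$ nothing is lost, because $y$ and $z$ are nilpotent. Thus
$$\sdepth(I^k)\leq\sdepth(L)+2\quad\text{and}\quad\sdepth(T/I^k)\leq\sdepth(S/L).$$
Now take $L$ from Theorem \ref{gap}(i), applied with $g+2$, or from Theorem \ref{gap}(ii).
\end{proof}

\end{document}
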